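\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Autoequivalences of hyperk\"ahler varieties]{Autoequivalences of hyperk\"ahler varieties and the N\'eron--Severi Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective hyperk\"ahler manifold. Lunts conjectured that the Zariski closure of the group of derived autoequivalences, acting on $H^\bullet(X,\Q)$, has the N\'eron--Severi Lie algebra of $X$ as its Lie algebra. We prove one inclusion for all $X$, and the full conjecture for every $X$ of $K3^{[n]}$, generalized Kummer or OG10 type. More generally, the conjecture holds throughout a deformation class with $b_2\geq5$ once a single member has a twisted derived equivalence with a suitable stable kernel.

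We also observe that Lunts' form of Kontsevich's monodromy conjecture fails for quintic threefolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The group $G^{eq}(X)$ and the Lie algebra $\g_{NS}(X)$}
Let $X$ be a smooth complex projective variety and put $H(X)=H^\bullet(X,\Q)$. We compare two Lie algebras acting on $H(X)$. The first is the N\'eron--Severi Lie algebra $\g_{NS}(X)$ of \cite{LL}, generated by the Lefschetz $sl_2$-triples of the ample classes. The second is the Lie algebra $L^{eq}(X)$ of the Zariski closure of $G^{eq}(X)$, the image of $Aut\,D^b(X)$ in $GL(H(X))$. For abelian varieties the two coincide \cite{GLO}.

\begin{conj}[{\cite[Conj.~1.2]{Lu}}]\label{conj}
If $X$ is a projective hyperk\"ahler manifold, then $L^{eq}(X)=\g_{NS}(X)$.
\end{conj}

Lunts checked this for K3 surfaces and noted that for their Hilbert squares it follows from \cite{Tae}. For arbitrary $X$ he proved that $L^{eq}(X)$ preserves the submodule $\g_{NS}(X)\cdot1$ and acts on it through $\g_{NS}(X)$ \cite[Thm.~3.5]{Lu}. We first extend this inclusion to the whole cohomology. Let $G_{NS}(X)\subset GL(H(X))$ be the connected algebraic $\Q$-group with Lie algebra $\g_{NS}(X)$.

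\begin{thm}\label{upper}
For every projective hyperk\"ahler manifold $X$, a subgroup of finite index in $G^{eq}(X)$ is contained in $G_{NS}(X)$. In particular $L^{eq}(X)\subset\g_{NS}(X)$.
\end{thm}

The opposite inclusion requires new autoequivalences. The evident ones (shifts, automorphisms, line bundles and $\bbP$-twists) all preserve the line spanned by the class of a point. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be a projective hyperk\"ahler manifold of $K3^{[n]}$, generalized Kummer or OG10 type. Then:

(1) $L^{eq}(X)=\g_{NS}(X)$.

(2) $D^b(X)$ has an autoequivalence whose kernel is a vector bundle on $X\times X$.

(3) If the Picard rank of $X$ is at least $3$, then $G^{eq}(X)$ is commensurable with an arithmetic subgroup of $G_{NS}(X)$.
\end{thm}

Maulik, Shen and Yin \cite{MSY} record as open whether every variety of $K3^{[n]}$ type has an autoequivalence with kernel of nonzero rank. Part (2) answers this question.

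The deformation type enters only through the existence of one \emph{stable Fourier bundle}. Roughly, this is a hyperholomorphic vector bundle which is the kernel of a twisted derived equivalence; see Definitions \ref{fourier} and \ref{good}.

\begin{thm}\label{criterion}
Let $X$ be a projective hyperk\"ahler manifold with $b_2(X)\geq5$. Assume that there is a stable Fourier bundle on some product $X_0\times Y_0$, where $X_0$ is deformation equivalent to $X$. Then statements (1)--(3) of Theorem \ref{main} hold for $X$.
\end{thm}

Such bundles were constructed by Markman \cite{Mar2} for $K3^{[n]}$ type, and in the recent preprints of Donovan--Wang--Zhang \cite{DWZ} for Kummer type and of Hartlieb--Shah \cite{HS} for OG10 type. We have not been able to construct one for OG6 type or for an arbitrary deformation type. In those cases Conjecture \ref{conj} remains open, and is reduced (for $b_2\geq5$) to finding one such bundle.

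\subsection{Earlier work and the method}
On Hilbert schemes and generalized Kummer varieties one can induce autoequivalences from the surface; see \cite{Tae,Bec} and the references in \cite{DWZ}. These varieties are special in moduli. Building on Verbitsky \cite{V1} and Buskin, Markman \cite{Mar2} showed how to carry a stable kernel along twistor lines to any member $X$ of the deformation class. Kapustka and Kapustka \cite{KK} showed that it remains an equivalence, and \cite{MSYZ} exploited the dependence of the resulting Brauer classes on the marking. The outcome is an equivalence $D^b(X,\alpha)\simeq D^b(Y,\beta)$. Our task is to achieve $\alpha=0$ for every $X$, since line bundles on $Y$ then act on $D^b(X)$.

To do so we make more kernels. Conjugating a line bundle $L^k$ on $Y$ by the equivalence gives a kernel whose B-field has the form $a+\nu/k$. For sufficiently divisible $k$, a monodromy operator makes this B-field algebraic modulo integral classes. It remains to move the new kernel along that monodromy. If $L$ has degree zero, the kernel is a Nahm transform in the sense of \cite{BJ}, so it is again hyperholomorphic. This settles Picard rank at least two. In Picard rank one we take $L$ ample and deform the kernel only locally. We then return to $X$ using Verbitsky's description of monodromy orbit closures \cite{V5}.

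\subsection{Organization of the paper}
Section 2 collects known facts, and Section 3 proves Theorem \ref{upper}. Section 4 studies Fourier bundles, and Section 5 proves Theorems \ref{main} and \ref{criterion}. The short Section 6 is independent of the rest and concerns the second conjecture of \cite{Lu}.

\section{Some generalities}

\subsection{The total Lie algebra}
A hyperk\"ahler manifold is a simply connected compact K\"ahler manifold $X$ whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. We write $\dim X=2n$ and $\Lambda=H^2(X,\Z)$. The Beauville--Bogomolov form is $q$, the Picard rank is $\rho$, and $U$ is the hyperbolic plane.

We recall some facts from \cite{LL,V2}. The Lefschetz triples $(e_u,h,f_u)$, for $u\in\Lambda_\Q$ with $q(u)\neq0$, generate a Lie algebra
$$\g(X)=\g_{-2}\oplus\g_0\oplus\g_2\simeq\so(\Lambda_\Q\oplus U_\Q),\qquad \g_0=\Q h\oplus\so(\Lambda_\Q).$$
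The summand $\so(\Lambda_\Q)$ acts by derivations and kills the Todd class. The maps $u\mapsto e_u$ and $u\mapsto\bar e_u:=q(u)f_u$ extend to equivariant linear isomorphisms from $\Lambda_\Q$ onto $\g_2$ and $\g_{-2}$. The operator $W$ acting by $i(p-p')$ on $H^{p,p'}(X)$ lies in $\so(\Lambda_\R)$. So does the Lie algebra $\mathfrak{su}(2)$ of any hyperk\"ahler structure. If $X$ is projective, then $\g_{NS}(X)=\so(NS(X)_\Q\oplus U_\Q)$, and it is generated by the $e_u,\bar e_u$ with $u\in NS(X)$.

\subsection{Periods and monodromy}
A period is an oriented positive plane in $\Lambda_\R$. The period of $X$ is spanned by the real and imaginary parts of $\sigma$. Let $Mon\subset O(\Lambda)$ be the monodromy group. We use the following results.

\begin{itemize}
\item[(P1)] \cite{Huy1,V4,Mar1} The period map is surjective on each component of the marked moduli space. A parallel transport operator which preserves the Hodge structures and takes a K\"ahler class to a K\"ahler class is induced by an isomorphism. The manifold $X$ is projective if and only if $NS(X)$ contains a class of positive square. If $NS(X)$ is zero or is generated by such a class, then the K\"ahler cone equals the positive cone.
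\item[(P2)] \cite{V4,BL} If $b_2\geq5$, then $Mon$ has finite index in $O(\Lambda)$.
\item[(P3)] \cite{V2}, \cite[\S5]{Mar2} Any two marked manifolds of Picard rank zero in the same component are joined by a chain of twistor lines, in which consecutive lines meet at points of Picard rank zero.
\item[(P4)] \cite[\S2.3]{V5}, \cite[\S8.3]{BL} Let $b_2\geq5$ and let $\Gamma\subset O(\Lambda)$ have finite index. Let $P$ be a period such that $R=P\cap\Lambda_\Q$ has dimension at most one. Then the closure of the orbit $\Gamma P$ contains every period that contains $R$.
\end{itemize}

\subsection{Hyperholomorphic bundles}
Let $Y$ be a hyperk\"ahler manifold of dimension $2n$, with a hyperk\"ahler structure of K\"ahler class $\omega$. A $2$-form is $SU(2)$-invariant if and only if it has type $(1,1)$ for every induced complex structure $I$. Invariant $2$-forms are primitive. A harmonic $(1,1)$-form is invariant if and only if its class is $q$-orthogonal to $\omega$. A bundle with a unitary connection is \emph{hyperholomorphic} if its curvature is invariant.

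For each $I$ the spinor bundle $S$ of $Y$ has a parallel identification with $\bigoplus_j\Omega^{0,j}_I$. If the curvature of a Hermitian bundle $M$ has type $(1,1)$ for $I$, then the Dirac operator $\cD$ on $S\otimes M$ becomes $\sqrt2(\bar\partial+\bar\partial^*)$. Hence
\begin{equation}\label{dirac}
\ker\cD=\bigoplus\nolimits_jH^j(Y_I,M).
\end{equation}

\begin{lemma}[Verbitsky \cite{V1,V3}]\label{vanishing}
Let $M$ be a hyperholomorphic bundle on $Y$.

(1) The numbers $\sum_jh^j(Y_I,M)$ and $h^0(Y_I,M)$ do not depend on $I$.

(2) Let $L$ be a holomorphic line bundle. If $q(c_1(L),\omega)>0$, then $H^j(Y,M\otimes L)=0$ for $j>n$. If $q(c_1(L),\omega)<0$, the same holds for $j<n$.
\end{lemma}

\begin{proof}
(1) follows from \eqref{dirac} and from the fact that holomorphic sections of $M$ are parallel.

(2) Give $L$ harmonic curvature. This is the sum of an invariant form and a multiple of the K\"ahler form. By the Lichnerowicz formula, on $\Omega^{0,j}\otimes M\otimes L$ we have $\cD^2=\Delta_0+t(j-n)$. Here $t$ has the sign of $q(c_1(L),\omega)$, and $\Delta_0$ is the sum of $\nabla^*\nabla$ and Clifford multiplication by an invariant form. Clifford multiplication by the three K\"ahler forms generates an action of $SU(2)$ on $S$ which commutes with $\Delta_0$. Its Weyl element $w$ maps $\Omega^{0,j}$ to $\Omega^{0,2n-j}$. So if $s\neq0$ is a harmonic $(0,j)$-form, then $\cD^2(ws)=-2t(j-n)ws$. Since $\cD^2\geq0$, we get $t(j-n)\leq0$.
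\end{proof}

\section{The inclusion $L^{eq}(X)\subset\g_{NS}(X)$}

\begin{proof}[Proof of Theorem \ref{upper}]
Write $\g=\g(X)$. After rescaling its odd part, the Mukai pairing is the rational form $\sum_j(-1)^{\lfloor j/2\rfloor}\int v_jw_{4n-j}$. It is invariant under $\g$. The group $G^{eq}(X)$ preserves this form and commutes with $W$ \cite[5.39, 5.44]{Huy2}. It also normalizes $\g$ \cite[Thm.~A]{Tae} and preserves a lattice \cite{AT}.

Let $\mathfrak m\subset\g$ be the smallest $\Q$-subspace with $W\in\mathfrak m_\R$. A rational operator which commutes with $W$ commutes with $\mathfrak m$. Hence $G^{eq}(X)$ lies in an arithmetic subgroup of the algebraic $\Q$-group $N$ of isometries which normalize $\g$ and centralize $\mathfrak m$.

Every derivation of $\g$ is inner. So $Lie\,N$ is the direct sum of the centralizer of $\mathfrak m$ in $\g$ and of $Lie\,Z$, where $Z$ is the group of isometries commuting with $\g$. Let $T\subset\Lambda_\Q$ be the orthogonal complement of $NS(X)$. Then $\mathfrak m\subset\so(T)$, and the common kernel of $\mathfrak m$ on $\Lambda_\Q\oplus U_\Q$ is $NS(X)_\Q\oplus U_\Q$. Therefore
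$$Lie\,N=\g_{NS}(X)\oplus\mathfrak t\oplus Lie\,Z,$$
where $\mathfrak t$ is the centralizer of $\mathfrak m$ in $\so(T)$, and the three summands commute.

The last two summands come from compact groups. Indeed, $\mathfrak t_\R$ commutes with $W$, so it preserves the period plane and its complement in $T_\R$, and both are definite. The group $Z(\R)$ commutes with $h$, so it preserves the grading and the Poincar\'e pairing. It also commutes with $W$ and with the $sl_2$-triple of an ample class. Hence it preserves the positive definite Hodge--Riemann form.

Thus the $\Q$-group $N^0/G_{NS}(X)$ has a compact group of real points. The image in it of an arithmetic subgroup of $N^0$ is discrete, hence finite.
\end{proof}

\section{Fourier bundles}

\subsection{Definitions}
Let $X,Y$ be hyperk\"ahler manifolds of dimension $2n$, not necessarily projective. By a \emph{twisted bundle} on $X\times Y$ we mean a smooth complex vector bundle $E$ of rank $r>0$ with a holomorphic structure on the $PGL_r$-bundle $\bbP(E)$. Write
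$$c_1(E)/r=a(E)+b(E),\qquad a(E)\in H^2(X,\Q),\quad b(E)\in H^2(Y,\Q).$$
Choose real closed forms $A$ on $X$ and $B$ on $Y$ representing these classes. Given a Hermitian metric on $E$, the Chern connection of $\bbP(E)$ lifts to a unitary connection on $E$ with curvature
$$\Theta_0-2\pi i(A+B)\cdot id,$$
where $\Theta_0$ is trace-free and of type $(1,1)$. Locally, adding a scalar $1$-form to the connection makes $E$ holomorphic. So $E$ is a locally free twisted sheaf, whose Brauer classes $\alpha,\beta$ have B-fields $a(E),b(E)$ up to sign. Every locally free twisted sheaf with topologically trivial Brauer classes arises in this way.

Tensoring with a smooth line bundle does not change $\bbP(E)$, and changes $a(E)$ by an arbitrary integral class. If $a(E)\in NS(X)_\Q$, we take $A$ of type $(1,1)$, and then $E$ is untwisted along $X$. In any case the restrictions $E_x=E|_{\{x\}\times Y}$ give untwisted holomorphic bundles $E_x\otimes E_{x'}^\vee$ on $Y$.

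Put $\kappa(E)=ch(E)e^{-c_1(E)/r}$. This is a Hodge class, as it is a characteristic class of $\bbP(E)$. Let $\varphi_E:H(X)\to H(Y)$ be the correspondence defined by $\kappa(E)\sqrt{td_{X\times Y}}$. Define $\varphi_{E^\vee}:H(Y)\to H(X)$ in the same way.

\begin{defn}\label{fourier}
A twisted bundle $E$ is a {\bfseries Fourier bundle} if:

(F1) each $E_x$ is simple, and $H^\bullet(Y,E_x\otimes E_{x'}^\vee)=0$ for $x\neq x'$;

(F2) $\varphi_E$ is invertible with inverse $\varphi_{E^\vee}$, maps $H^j(X)$ to $H^{4n-j}(Y)$, and conjugates $\g(X)$ to $\g(Y)$.
\end{defn}

Condition (F2) is topological. Assume that it holds. Conjugation by $\varphi_E$ takes $\g_k(X)$ to $\g_{-k}(Y)$. So the formula
\begin{equation}\label{psi}
\varphi_E\,\bar e_u\,\varphi_E^{-1}=\pm e_{\psi u}
\end{equation}
defines, up to a global sign, an isomorphism $\psi:H^2(X,\Q)\to H^2(Y,\Q)$. It intertwines the two orthogonal Lie algebras, so it multiplies $q$ by a constant. Since $\varphi_E$ commutes with $W$, the map $\psi$ is an isomorphism of Hodge structures, and the constant is positive. We fix the sign so that $\psi$ preserves the positive cones. The relation $\varphi_E\xi=(\psi\xi\psi^{-1})\varphi_E$, for $\xi\in\so(H^2(X,\Q))$, says that
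\begin{equation}\label{inv}
\kappa(E)\ \text{ is killed by }\ \xi\otimes1+1\otimes\psi\xi\psi^{-1}.
\end{equation}

If $X$ is projective, then so is $Y$, by (P1). In this case (F1) holds if and only if $\Phi_E:D^b(X,\alpha)\to D^b(Y,\beta)$ is an equivalence. This is the twisted Bondal--Orlov--Bridgeland criterion \cite[Thm.~3.2.1]{Cal}.

\begin{defn}\label{good}
A K\"ahler class $\omega$ on $X$ is {\bfseries good} for a Fourier bundle $E$ if $\psi\omega$ is K\"ahler and $E$ is slope stable with respect to $\omega+c\,\psi\omega$ for some $c>0$. We call $E$ {\bfseries stable} if it has a good class.
\end{defn}

In this language the constructions mentioned in the introduction read as follows.

\begin{thm}[{\cite{Mar2}, \cite{DWZ}, \cite[Thm.~5.8]{HS}}]\label{input}
In each of the deformation classes $K3^{[n]}$, $Kum_n$ $(n\geq2)$ and OG10, there are projective manifolds $X_0,Y_0$ and a stable Fourier bundle on $X_0\times Y_0$.
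\end{thm}

In the first two cases the bundle is untwisted, and lives on a product of Hilbert schemes or of generalized Kummer varieties. Condition (F2) then follows from \cite[Thm.~A]{Tae} and \cite[Lemma 4.1]{Mar2}. For OG10, the topological triviality of the Brauer classes and (F2) are part of the construction; see \cite[\S2.2]{HS}.

\subsection{Twistor deformations}
The results of this subsection are essentially those of \cite[\S5]{Mar2} and \cite[Thm.~2.3]{KK}. We prove them in the form that we need.

\begin{lemma}\label{hyperhol}
Let $E$ be a Fourier bundle. A K\"ahler class $\omega$ is good if and only if there are hyperk\"ahler structures on $X$ and $Y$, the first with K\"ahler class $\omega$, and a Hermitian metric on $E$, such that $\Theta_0$ is invariant under the diagonal $SU(2)$. The K\"ahler class of $Y$ is then a positive multiple of $\psi\omega$. The good classes form an open set.
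\end{lemma}

\begin{proof}
Let $\omega$ be good. Choose hyperk\"ahler structures whose triples of K\"ahler classes correspond under $c\psi$. By \eqref{inv} the class $c_2(\cEnd E)$ is $SU(2)$-invariant. By stability $\bbP(E)$ has a Hermite--Einstein connection \cite{Per}. Verbitsky's theorem \cite{V1} says that a Hermite--Einstein bundle with invariant $c_1$ and $c_2$ is hyperholomorphic. Applied to $\cEnd E$, it shows that $\Theta_0$ is invariant.

Conversely, let $\Theta_0$ be invariant. Then $E$ is a twisted bundle for every induced complex structure, so $\psi$ preserves all the induced Hodge structures. Hence $\psi\omega$ is proportional to the K\"ahler class of $Y$, and the factor is positive by our choice of sign. Invariant forms are primitive, so the connection on $\bbP(E)$ is Hermite--Einstein and $E$ is polystable. It is simple by (F1), hence stable.

Openness follows from the implicit function theorem. Indeed, the linearized Hermite--Einstein equation is given by the Laplacian on trace-free Hermitian endomorphisms, and this operator is invertible for a stable bundle.
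\end{proof}

\begin{prop}\label{transport}
Let $E$ be a stable Fourier bundle on $X\times Y$, and let $\gamma:H^2(X,\Z)\to H^2(X',\Z)$ be a parallel transport operator. Then there is a stable Fourier bundle $E'$ on some $X'\times Y'$ with $a(E')=\gamma\,a(E)$.
\end{prop}

\begin{proof}
Let $\omega$ be good. By Lemma \ref{hyperhol}, $E$ is a twisted bundle on each fiber $X_I\times Y_I$ of the diagonal twistor family. It satisfies (F1) there, by Lemma \ref{vanishing}(1) applied to the hyperholomorphic bundles $E_x\otimes E_{x'}^\vee$. So it is a Fourier bundle on each fiber, and it is stable by Lemma \ref{hyperhol}.

If $X_I$ has Picard rank zero, then so does $Y_I$. Both K\"ahler cones are then the positive cones, and all twisted subsheaves of $E$ have the same slope. So stability means that there is no subsheaf of intermediate rank, and every K\"ahler class on $X_I$ is good. We may therefore continue along any twistor line through $X_I$.

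A very general good class on $X$ defines a twistor line which contains a point of Picard rank zero. So does a very general K\"ahler class on $X'$. Join these two points by a chain as in (P3), using the markings related by $\gamma$, and carry $E$ along it.
\end{proof}

\subsection{Small deformations}
Without stability we can still deform locally.

\begin{prop}\label{local}
Let $E$ be a Fourier bundle on $X\times Y$, with $X$ projective. For every sufficiently small deformation $X_t$ of $X$ there is a deformation $Y_t$ of $Y$ such that $E$ deforms to a Fourier bundle on $X_t\times Y_t$.
\end{prop}

\begin{proof}
Put $m=b_2(X)-2=b_2(Y)-2$. Since $\Phi_E$ is an equivalence, the Kodaira--Spencer map and the Yoneda product give $R^jp_{X*}\cEnd E\simeq\wedge^jT_X$. By the Leray spectral sequence, $H^1(\cEnd E)=0$ and
$$h^2(\cEnd E)\leq h^2(\cO_X)+h^1(T_X)+h^0(\wedge^2T_X)=m+2.$$
As $h^2(\cO_{X\times Y})=2$, the trace-free part satisfies $h^1(\cEnd_0E)=0$ and $h^2(\cEnd_0E)\leq m$.

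The germ $Def(X)\times Def(Y)$ is smooth of dimension $2m$. By Kuranishi theory with parameters, $\bbP(E)$ deforms over a subgerm $\Sigma$ cut out by at most $m$ equations. Hence $\dim\Sigma\geq m$. Condition (F2) persists over $\Sigma$, so $\psi$ remains a morphism of Hodge structures there. By the local Torelli theorem, the locus where this happens is the graph of an isomorphism $Def(X)\to Def(Y)$. This graph is smooth of dimension $m$, so it equals $\Sigma$ as a set.

It remains to check (F1). Consider the trace map
$$Rp_{13*}(p_{12}^*E\otimes p_{32}^*E^\vee)\to\cO_\Delta[-2n]$$
in the family. It is an isomorphism on the central fiber, because $\Phi_E$ is fully faithful. By properness it is an isomorphism on nearby fibers. Now (F1) follows by base change to a point $(x,x')$.
\end{proof}

\subsection{Conjugating a line bundle}
Let $E$ be a Fourier bundle on $X\times Y$, with $X$ projective, and put $a=a(E)$. Let $L$ be a line bundle on $Y$ whose class $\ell$ satisfies $q(\ell)\neq0$. By \eqref{psi},
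$$\varphi_E^{-1}e_\ell\,\varphi_E=\bar e_\mu,\qquad\text{where }\ \mu=\pm\psi^{-1}\ell\in NS(X)_\Q.$$
Put $\nu=\mu/q(\mu)$. Replacing $L$ by $L^k$ replaces $\nu$ by $\nu/k$.

We call $L$ \emph{admissible} if the groups $H^j(Y,E_x\otimes E_{x'}^\vee\otimes L)$ vanish, for all $x,x'$, outside one fixed degree $j=d$. The remaining groups then form a twisted bundle on $X\times X$, namely
$$E[L]=R^dp_{13*}\cM,\qquad \cM=p_{12}^*E\otimes p_{32}^*E^\vee\otimes p_2^*L.$$
Its underlying smooth bundle is the bundle of fiberwise harmonic forms. Up to a shift, $E[L]$ is the kernel of $\Phi_E^{-1}\circ(L\otimes-)\circ\Phi_E$. By Serre vanishing, all large powers of an ample line bundle are admissible.

\begin{lemma}\label{compose}
If $L$ is admissible, then $E[L]$ is a Fourier bundle and $a(E[L])=a+\nu$. The correspondence $ch(E[L])\sqrt{td_{X\times X}}$ acts on $H(X)$ as
\begin{equation}\label{action}
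(-1)^d\,e^{-a}\exp(\bar e_\mu)\,e^{a}.
\end{equation}
\end{lemma}

\begin{proof}
Condition (F1) holds because $E[L]$ is the kernel of an equivalence. By the index theorem for families, the correspondence acts as $(-1)^de^{-a}\varphi_{E^\vee}e^\ell\varphi_Ee^a$. By (F2) this is \eqref{action}.

Put $s=q(\mu)$, so that $\bar e_\mu=sf_\mu$. In the group $SL_2$ of the triple $(e_\mu,h,f_\mu)$ we have
$$\exp(sf_\mu)=\exp(e_\mu/s)\,w\,\exp(e_\mu/s),\qquad w=\begin{pmatrix}0&-1/s\\ s&0\end{pmatrix}.$$
So \eqref{action} equals $(-1)^de^{-a+\nu}\,w\,e^{a+\nu}$. The operator $w$ reverses degrees. Its class therefore lies in $\bigoplus_jH^j(X)\otimes H^j(X)$, and has no component of degree two. Comparing terms of degree two gives
$$a(E[L])=a+\nu,\qquad b(E[L])=-a+\nu,\qquad\varphi_{E[L]}=(-1)^dw.$$
Clearly $w$ normalizes $\g(X)$. By Serre duality, $E[L]^\vee$ with its factors exchanged is $E[L^{-1}]$, and replacing $L$ by $L^{-1}$ replaces $w$ by $w^{-1}$. This proves (F2).
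\end{proof}

\begin{prop}\label{nahm}
Let $\omega$ be a good class for $E$. Assume that $\ell\neq0$ and $q(\ell,\psi\omega)=0$. Then $L$ is admissible and $E[L]$ is stable.
\end{prop}

\begin{proof}
We have $q(\ell)<0$ by the Hodge index theorem. By openness there are good classes $\omega_+,\omega_-$ with $\pm q(\ell,\psi\omega_\pm)>0$. The holomorphic bundle $E_x\otimes E_{x'}^\vee$ is hyperholomorphic for each of the classes $\psi\omega_+$ and $\psi\omega_-$. Applying Lemma \ref{vanishing}(2) to both, we see that $L$ is admissible with $d=n$.

For stability we argue as in \cite{BJ}. Use the hyperk\"ahler structures and the connection on $E$ given by $\omega$. The harmonic curvature of $L$ is invariant, because $q(\ell,\psi\omega)=0$. So the curvature of $\cM$ is the sum of an invariant form and the scalar form $-2\pi i(p_1^*A-p_3^*A)$. Over a ball $O\subset X\times X$ we remove the scalar form by adding a scalar $1$-form to the connection. Then $\cM$ is holomorphic on $O\times Y$ for every induced complex structure $I$.

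By \eqref{dirac}, $E[L]$ is the bundle of kernels of the Dirac operators along $Y$. Give it the unitary connection obtained by $L^2$-projection. This connection does not involve a choice of $I$. For a given $I$, write $\bar\partial_\cM=\bar\partial_O+\bar\partial_Y$. By \eqref{dirac} again, the $(0,1)$-part of the projected connection is the operator which $\bar\partial_O$ induces on $\bar\partial_Y$-cohomology. It is integrable, since $\bar\partial_O^2=0$. So the curvature of $E[L]$ over $O$ has type $(1,1)$ for every $I$, that is, it is invariant.

The scalar $1$-form does not affect the trace-free curvature. Hence $\omega$ is good for $E[L]$ by Lemma \ref{hyperhol}.
\end{proof}

\section{Conjecture \ref{conj} for hyperk\"ahler manifolds with a Fourier bundle}

In this section $X$ satisfies the assumptions of Theorem \ref{criterion}. Our goal is a Fourier bundle on some $X\times Y$ which is untwisted along $X$.

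\subsection{A lemma on B-fields}

\begin{lemma}\label{arith}
Let $V\subset\Lambda_\Q$ be a nondegenerate indefinite subspace of dimension at least $3$. Let $a,\nu\in V$ with $q(\nu)\neq0$. Then for every sufficiently divisible $k>0$ there is $\gamma\in Mon$, acting trivially on $V^\perp$, such that
$$\gamma(a+\nu/k)\in\Lambda+\Q\nu.$$
\end{lemma}

\begin{proof}
Let $Spin(V)$ act trivially on $V^\perp$, and let $\Gamma_1\subset Spin(V)(\Q)$ be the preimage of $Mon$. By (P2), $\Gamma_1$ has finite index in the stabilizer of $\Lambda$. By strong approximation \cite[Thm.~7.12]{PR}, its closure $K$ in $Spin(V)(\bbA_f)$ is open.

There are finitely many primes $p$ with $a\notin\Lambda\otimes\Z_p$. For each of them choose an open subgroup $K_p\subset Spin(V)(\Q_p)$ contained in $K$. We have $\so(V)\nu=\nu^\perp$, and this is a complement to $\Q\nu$ in $V$. So the $K_p$-orbit of the point $[\nu]$ is open in $\bbP(V\otimes\Q_p)$. If $k$ is sufficiently divisible, this orbit contains $[\nu+ka]$. Thus there is $g_p\in K_p$ with $g_p(a+\nu/k)\in\Q_p\nu$. At the other primes put $g_p=1$.

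The resulting element $g\in K$ satisfies
$$g(a+\nu/k)\in\Lambda\otimes\hat\Z+\bbA_f\nu=\Lambda\otimes\hat\Z+\Q\nu.$$
This is an open condition on $g$, so some $\gamma\in\Gamma_1$ satisfies it. Finally, the rational points of the right side form the set $\Lambda+\Q\nu$.
\end{proof}

\subsection{Picard rank at least two}

\begin{prop}\label{rank2}
If $\rho\geq2$, there is a stable Fourier bundle $F$ on some $X\times Y'$ with $a(F)\in NS(X)_\Q$.
\end{prop}

\begin{proof}
Proposition \ref{transport} gives a stable Fourier bundle $E$ on some $X\times Y$. By openness there is a good class $\omega$ whose orthogonal projection to $NS(X)_\R$ is rational. Since $\rho\geq2$, some nonzero $\lambda\in NS(X)$ is orthogonal to $\omega$. Let $L$ be a line bundle on $Y$ whose class is a nonzero multiple of $\psi\lambda$.

By Proposition \ref{nahm} and Lemma \ref{compose}, $E[L^k]$ is a stable Fourier bundle for every $k>0$. Its B-field is $a(E)+\nu/k$, where $\nu$ is a nonzero multiple of $\lambda$. Choose $k$ and $\gamma$ by Lemma \ref{arith}, with $V=\Lambda_\Q$, and carry $E[L^k]$ along $\gamma$ by Proposition \ref{transport}. We obtain a stable Fourier bundle $F$ on some $X\times Y'$ with $a(F)\in\Lambda+\Q\lambda$. Tensoring with a smooth line bundle removes the integral part.
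\end{proof}

\subsection{Picard rank one}

\begin{prop}\label{rank1}
If $\rho=1$, there is a Fourier bundle $F$ on some $X\times Y'$ with $a(F)\in NS(X)_\Q$.
\end{prop}

\begin{proof}
Let $P$ be the period of $X$, and put $R=P\cap\Lambda_\Q$ and $V=R^\perp$. If $P$ were rational, we would have $\rho=b_2-2\geq3$. So $\dim R\leq1$. The space $V$ is nondegenerate and indefinite, has dimension at least $4$, and contains $NS(X)$.

We first find a bundle whose B-field lies in $V$. Choose a rational period $P'\supset R$. By (P1) it is the period of a marked deformation $X'$ of $X$. This manifold is projective of Picard rank $b_2-2$, and $NS(X')\subset V$. Apply Proposition \ref{rank2} to $X'$ and return to $X$ by Proposition \ref{transport}. We get a Fourier bundle $E$ on some $X\times Y$ with $a(E)\in V$.

Let $L$ be ample on $Y$, and let $k$ be large and sufficiently divisible. By Lemma \ref{compose}, $E[L^k]$ is a Fourier bundle with B-field $a'=a(E)+\nu/k$, where $\nu$ spans $NS(X)_\Q$. By Lemma \ref{arith} there is $\gamma_0\in Mon$ which fixes $R$ and satisfies
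$$\gamma_0a'\in\Lambda+NS(X)_\Q.$$
By Proposition \ref{local} there is a neighborhood $O$ of $P$ in the period domain with the following property. Each $P_t\in O$ is the period of a small deformation $X_t$, and some $X_t\times Y_t$ carries a Fourier bundle with B-field $a'$.

Let $\Gamma\subset Mon$ be the stabilizer of $a'$ modulo $\Lambda$. It has finite index. The period $\gamma_0^{-1}P$ meets $\Lambda_\Q$ in $R$. By (P4), the closure of its $\Gamma$-orbit contains $P$. So $P_t=\gamma_1\gamma_0^{-1}P$ lies in $O$ for some $\gamma_1\in\Gamma$.

Put $\gamma=\gamma_0\gamma_1^{-1}$. Then $\gamma:H^2(X_t,\Z)\to H^2(X,\Z)$ is a parallel transport operator which preserves the Hodge structures, and hence the positive cones. Since $\rho=1$, the K\"ahler cone of $X$ is its positive cone. By (P1), $\gamma$ is induced by an isomorphism $X\simeq X_t$. Pulling back, we get a Fourier bundle on $X\times Y_t$ with B-field $\gamma a'$. We have $\gamma a'\equiv\gamma_0a'$ modulo $\Lambda$, and we remove the integral part as before.
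\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{criterion}}
The three deformation classes of Theorem \ref{main} have $b_2\geq7$. So by Theorem \ref{input} it suffices to prove Theorem \ref{criterion}.

Propositions \ref{rank2} and \ref{rank1} give a Fourier bundle $F$ on some $X\times Y$ with $a=a(F)\in NS(X)_\Q$. It defines an equivalence $D^b(X)\simeq D^b(Y,\beta)$. If $L$ is a sufficiently large power of an ample line bundle on $Y$, then $F[L]$ is an untwisted vector bundle on $X\times X$. It is the kernel of an autoequivalence of $D^b(X)$, which proves (2).

By Lemma \ref{compose} this autoequivalence acts on $H(X)$ by the unipotent operator $e^{-a}\exp(\bar e_\mu)e^a$. Hence its logarithm $e^{-a}\bar e_\mu e^a$ lies in $L^{eq}(X)$. Tensoring with line bundles shows that $e_u\in L^{eq}(X)$ for all $u\in NS(X)_\Q$. In particular conjugation by $e^a$ preserves $L^{eq}(X)$, and so $\bar e_\mu\in L^{eq}(X)$. As $L$ varies, the classes $\mu=\pm\psi^{-1}c_1(L)$ span $NS(X)_\Q$. Therefore $L^{eq}(X)$ contains generators of $\g_{NS}(X)$. Together with Theorem \ref{upper}, this proves (1).

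For (3) we use the theorem of Benoist and Miquel \cite{BM}, which extends work of Raghunathan, Venkataramana and Oh. It implies that a discrete Zariski dense subgroup of a simple real algebraic group of real rank at least two is a lattice, provided that it contains a lattice in the unipotent radical of a proper parabolic subgroup. For $\rho\geq3$ the Lie algebra $\g_{NS}(X)_\R=\so(2,\rho)$ is simple of real rank two. By Theorem \ref{upper} and (1), the group $G^{eq}(X)\cap G_{NS}(X)$ has finite index in $G^{eq}(X)$ and is Zariski dense in $G_{NS}(X)$. It contains the lattice $\{e^u\mid u\in NS(X)\}$ of such a unipotent radical. So it is a lattice in $G_{NS}(X)(\R)$. It is contained in an arithmetic subgroup, and therefore has finite index in that subgroup. \qed

\section{Kontsevich's conjecture for quintic threefolds}

The second conjecture of Lunts \cite[Conj.~1.5]{Lu} concerns mirror families $\mathcal X$ and $\mathcal X^\vee$. It predicts that the monodromy group of one family and the group $G^{eq}$ of a very general member of the other are isomorphic up to finite groups. This means that they are related by passing to subgroups of finite index and to quotients by finite normal subgroups. Lunts proved it for K3 surfaces and abelian varieties.

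\begin{prop}
For a general quintic threefold $X$, the image of $G^{eq}(X)$ in $Sp(H^{even}(X,\Q))$ is an arithmetic subgroup. The conjecture fails for the family of quintics and its Batyrev mirror.
\end{prop}

\begin{proof}
A general quintic contains a line $C$ with normal bundle $\cO(-1)^{\oplus2}$ \cite{Ka}. The sheaves $\cO_C(-1)$ and $\cO_C$ are spherical. Their Mukai vectors $[C]$ and $[C]+[pt]$ are linearly independent and orthogonal. So their spherical twists act as commuting transvections, which generate a subgroup $\Z^2\subset G^{eq}(X)$. The image of $G^{eq}(X)$ in the symplectic group preserves a lattice and is Zariski dense \cite[Thm.~6.2]{Lu}. A Zariski dense subgroup of an integral symplectic group which contains two such transvections has finite index \cite[Lemma 1]{BDN}. This proves the first statement.

The monodromy of the mirror family acts on the even cohomology through a finite group. Up to finite groups, it acts on $H^3$ through the group $\Z*\Z/5$ of \cite{BT}. So it contains no copy of $\Z^2$. The property of containing $\Z^2$ is invariant under isomorphism up to finite groups.
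\end{proof}

\end{document}
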